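\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\spn}{span}
\newcommand{\F}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\ii}{\mathbf i}
\newcommand{\jj}{\mathbf j}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
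\newcommand{\cP}{\mathcal P}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\lb}{\llbracket}
\newcommand{\rb}{\rrbracket}

\begin{document}
\title{Combinatorics without Closed Orbits:\\ Lossless Expansion of Morgenstern Ramanujan Graphs\\ of Polylogarithmic Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lossless vertex expansion does not follow from eigenvalue bounds, and it is an old question whether the Ramanujan graphs of number theory have it nevertheless. Kamber and Kaufman found Morgenstern graphs that do not: a closed orbit of a subgroup gives a set of $O(|X|^{1/2})$ vertices with no unique neighbors. They suggested that expansion should be lossless when there is no such orbit.

We prove this for Morgenstern graphs of at least polylogarithmic degree. Let $X$ be the $(q+1)$-regular Morgenstern graph of an irreducible level of degree $m$, in characteristic at least $5$, so that $|X|\asymp q^{3m}$. Either the level has the symmetry used by Kamber and Kaufman, or every set $Y$ of vertices has at least $\bigl(q+1-O(m^5|Y|^{1/(3m-4)})\bigr)|Y|$ neighbors. This gives explicit Ramanujan Cayley graphs of degree $(\log|X|)^{O(1/\epsilon)}$ in which all sets of size at most $|X|^{1-\epsilon}$ expand losslessly. The girth of these graphs accounts only for sets of size $|X|^{1/3}$. For composite levels we determine the exponent at which lossless expansion fails, and it is the exponent of a closed orbit.

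The proof runs the closed orbit method backwards. A set that expands badly gives a configuration doubly ruled by conics. Polynomial interpolation turns the two rulings into vector fields, these satisfy the Serre relations of affine $\fsl_2$, and from the relations we recover a subfield of index two. The case of fixed degree, which includes the conjecture of Kamber and Kaufman on LPS graphs, remains open.
\end{abstract}

\section{Introduction}

\paragraph{On lossless expansion, and number theoretic Ramanujan graphs.}
Let $X$ be a $(q+1)$-regular graph, and for a set $Y$ of vertices let $N(Y)$ be the set of vertices adjacent to some vertex of $Y$. We say that $Y$ \emph{expands losslessly} if $|N(Y)|\ge(q+1-o(q))|Y|$. A \emph{unique neighbor} of $Y$ is a vertex adjacent to exactly one vertex of $Y$. If $|N(Y)|\ge(q+1-K)|Y|$, then $Y$ has at least $(q+1-2K)|Y|$ unique neighbors.

The graph is \emph{Ramanujan} if its eigenvalues other than $\pm(q+1)$ are at most $2\sqrt q$ in absolute value. The classical examples are the LPS graphs \cite{LPS} and their function field analogues, the Morgenstern graphs \cite{Mor}. Both are Cayley graphs coming from quaternion algebras. This paper is about their vertex expansion.

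\subsection{Vertex Expansion of Ramanujan Graphs}

Kahale \cite{Kah} proved that small sets in a Ramanujan graph expand by about half the degree, and that eigenvalue bounds cannot give more. Large girth gives lossless expansion of very small sets \cite{Kah,MM,Chen}. For the bipartite LPS and Morgenstern graphs this covers sets of size $|X|^{1/3-\epsilon}$, and we know of no larger range for them in the literature. McKenzie and Mohanty \cite{MM} showed that large girth and a nearly optimal spectrum together still allow sets that expand by only half the degree.

Kamber and Kaufman \cite{KK} showed that such sets occur in some Morgenstern graphs. Their set has size $O(|X|^{1/2})$, and it comes from a closed orbit of $\PGL_2(\F_q((t^2)))$ inside $\PGL_2(\F_q((t)))$. They proposed that the absence of such orbits should force lossless expansion, and conjectured that in the LPS graphs all sets of size at most $|X|^{1-\epsilon}$ expand losslessly. The question has recently come up again in connection with quantum locally testable codes \cite{CLRTT}.

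Lossless expanders have been obtained by other means. There are one-sided constructions of constant degree \cite{CRVW}, and algebraic constructions of unbalanced graphs with polylogarithmic left degree \cite{GUV,KT,CGRZ}. Hsieh, Lubotzky, Mohanty, Reiner and Zhang \cite{HLMRZ} constructed two-sided lossless expanders of constant degree, by a graph product which is not known to give Ramanujan graphs. A random regular graph is lossless with high probability and Ramanujan with positive probability \cite{HMY}, but this gives no explicit example.

We show that the Morgenstern graphs themselves are examples, once the degree is allowed to grow slowly.

\begin{thm}[Number theoretic Ramanujan graphs that are lossless expanders]\label{thm:family}
For every $0<\epsilon<1$ there is an explicit infinite family of $(q+1)$-regular Morgenstern Ramanujan graphs $X$, with $q\to\infty$ and $q=O_\epsilon((\log|X|)^{20/\epsilon})$, such that every $Y\subset X$ with $|Y|\le|X|^{1-\epsilon}$ satisfies
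\[
|N(Y)|\ge\bigl(q+1-q^{1-\epsilon/4}\bigr)|Y|.
\]
\end{thm}

The set $Y$ is arbitrary, so when $X$ is bipartite the expansion is two-sided.

\subsection{Closed Orbits are the Only Obstruction}\label{subsec:results}

\paragraph{The graphs.}
Throughout, $k=\F_q$ has characteristic at least $5$, and $\alpha\in k$ is a non-square. Let $A$ be the quaternion algebra over $k(z)$ with
\[
\ii^2=\alpha,\qquad \jj^2=1-z^2,\qquad \jj\ii=-\ii\jj .
\]
The conic $\cC=\{a\in k(\ii):a\bar a=-1\}$ has $q+1$ points. For $a\in\cC$ put
\[
\gamma_a=1+z+a\jj,\qquad\text{so that}\qquad \gamma_a\gamma_{-a}=2(1+z).
\]
A \emph{level} is a monic $g\in k[z]$ of degree $m\ge2$ which is prime to $z(z^2-1)$. Let $R=k[z]/(g)$, and let $A_R$ be the algebra over $R$ with the same basis and relations as $A$. The \emph{Morgenstern graph} $X_g$ has as vertices the subgroup of $A_R^\times/R^\times$ generated by the $\gamma_a$, with $x$ adjacent to $x\gamma_a$. It is a simple $(q+1)$-regular graph with at most $q^{3m}$ vertices.

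Morgenstern's variable is $u=2/(1+z)$, and the variable of Kamber and Kaufman is $t=1/z$. For $g$ irreducible of even degree, $X_g$ is a Ramanujan Cayley graph of $\PGL_2(\F_{q^m})$ or $\PSL_2(\F_{q^m})$ \cite[Theorem 4.13]{Mor}. The examples of \cite[Section 2]{KK} have $g(-z)=g(z)$. For large $q$ there are no others.

\begin{thm}[A dichotomy for Morgenstern graphs]\label{thm:dichotomy}
There is an absolute constant $C$ with the following property. Let $g$ be an irreducible level of even degree $m$.
\begin{enumerate}
\item If $g(-z)=g(z)$, then $X_g$ contains a non-empty set of size $O(|X_g|^{1/2})$ with no unique neighbors.
\item Otherwise, every $Y\subset X_g$ satisfies
$|N(Y)|\ge\bigl(q+1-Cm^5|Y|^{1/(3m-4)}\bigr)|Y|$.
\end{enumerate}
\end{thm}

The first part is the construction of \cite{KK}, and the second is new. It gives lossless expansion up to size $|X_g|^{1-\epsilon}$ when $q\ge m^{O(1/\epsilon)}$. When $q\ge m^{18m}$ and $m\to\infty$, it gives lossless expansion of all sets of density at most $q^{-5}$.

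\paragraph{Arbitrary levels.}
A composite level can be partly symmetric. Put
\[
g_0=\gcd\bigl(g(z),g(-z)\bigr),\qquad s=\deg g_0,\qquad d=3m-1-\max(3,\tfrac32s).
\]
Since $g(0)\ne0$, the polynomial $g_0$ is even, and so is the number $s$. Note that $d\ge m$. Our main theorem is the following.

\begin{thm}[Vertex expansion at every level]\label{thm:main}
There is an absolute constant $C$ such that for every level $g$ and every $Y\subset X_g$,
\[
|N(Y)|\ge\bigl(q+1-Cm^5|Y|^{1/d}\bigr)|Y|.
\]
\end{thm}

Both the range and the error term are close to optimal.

\begin{prop}[Closed orbits]\label{prop:examples}
\begin{enumerate}
\item Every $X_g$ contains a non-empty set of size at most $2q^{3m-3s/2}$ with no unique neighbors.
\item If $q=q_0^3$ and $\alpha,g$ are defined over $\F_{q_0}$, then some non-empty $Y\subset X_g$ with $|Y|\le q_0^{3m}$ satisfies $|N(Y)|\le(q+1-|Y|^{1/3m})|Y|$.
\end{enumerate}
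\end{prop}

Thus if $m\to\infty$ and $\log q/\log m\to\infty$, lossless expansion first fails at size $q^{(3m-3s/2)(1+o(1))}$, which is the size of the closed orbit.

\subsection{From a Non-Expanding Set to a Subfield}

The neighbors of a vertex $x$ lie on the conic $b\mapsto x\gamma_b$. If $Y$ expands badly, we get a set $T$ of points, each lying on two such conics, where each of these conics contains many points of $T$. If $T$ is small, many polynomials of low degree vanish on it, and they must vanish on the conics as well.

\paragraph{The polynomial method gives two directions.}
The tangent directions of all the conics through a point form the nilpotent cone in a copy of $\fsl_2$. One polynomial cuts this cone in two lines. So the two conics at a point of $T$, which were chosen arbitrarily, are tangent to two algebraic vector fields $E$ and $F$. This alone cannot give expansion beyond $(q+1)/2$, because closed orbits really do have two conics through every point.

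\paragraph{The Serre relations give a subfield.}
If at least four independent equations vanish on $T$, then $E$ and $F$ satisfy the Serre relations of affine $\fsl_2$, up to terms of lower order. The differentials of the equations can be viewed as elements of $A$. We show that their repeated derivatives along $E$ and $F$ span a space which grows only half as fast as $A$ does. We then show that such a space must be defined over a subfield of index two in $k(z)$. The ramification of $A$ forces this subfield to be $k(z^2)$, and the number of independent equations is then at most $3s/2$.

\paragraph{Earlier ideas.}
We use interpolation in the manner of Dvir \cite{Dvir}, and the minimal degree argument from the joints problem \cite{GK10}. The polynomial method was applied to lossless expansion by Guruswami, Umans and Vadhan \cite{GUV}. Kalev and Ta-Shma \cite{KT} use the fact that, in their graph, an equation determines a single curve through each of its non-singular points. The passage from points on two curves to doubly ruled varieties is due to Guth and Katz \cite{GK15} in dimension three; see also \cite{GZ}. Studying vector fields through the graded Lie algebra of their brackets goes back to Tanaka \cite{Tan}. None of these results is used below, and the proof of Theorem~\ref{thm:main} does not use the Ramanujan property.

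\subsection{Vertex Expansion in Fixed Degree}

Theorem~\ref{thm:main} says nothing when $q<Cm^5$. We interpolate in about $3m$ variables and differentiate about $m^2$ times, and the degrees of the resulting polynomials must stay below $q$. Nor does the argument apply to the LPS graphs, whose generators are not the points of a curve over the constant field. So the conjecture of \cite{KK} is not settled here. Our results suggest the following counterpart to it.

\begin{conjecture}[Morgenstern graphs of fixed degree]
For all $\epsilon,\delta>0$ and every sufficiently large fixed $q$, if $g$ is irreducible, of large degree and not even, then every $Y\subset X_g$ with $|Y|\le|X_g|^{1-\epsilon}$ satisfies $|N(Y)|\ge(1-\delta)(q+1)|Y|$.
\end{conjecture}

\subsection*{Structure of this Article}

In Section~\ref{sec:graphs} we deduce the theorems above from a lower bound on the size of doubly ruled sets, Theorem~\ref{thm:ruled}, and we prove Proposition~\ref{prop:examples}. The other sections prove Theorem~\ref{thm:ruled}. Section~\ref{sec:conormal} constructs the vector fields, Section~\ref{sec:serre} uses the Serre relations to bound the span of the derivatives, and Section~\ref{sec:subfield} recovers the subfield.

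\section{Morgenstern Graphs and Doubly Ruled Sets}\label{sec:graphs}

\subsection{The Lie Algebra and its Dual}

Let $\KK=k((1/z))$, with the usual degree, and let $\Lambda$ be the space of pure quaternions over $\KK$. It has the bracket $[x,y]=xy-yx$ and the symmetric form $(x,y)=\frac12(xy+yx)$, which satisfy $([x,y],w)=(x,[y,w])$. Put
\[
\deg(x_1\ii+x_2\jj+x_3\ii\jj)=\max(\deg x_1,\,1+\deg x_2,\,1+\deg x_3).
\]
For a $k$-subspace $V$ of $\Lambda$ or $\KK$, let $V_{\le n}$ be its elements of degree at most $n$. Since $(\jj/z)^2=-1+z^{-2}$, division by $z^n$ identifies $\Lambda_{\le n}/\Lambda_{\le n-1}$ with the pure part of a quaternion algebra over $k$, that is, with $\fsl_2(k)$. We write $x_{[n]}\in\fsl_2(k)$ for the image of $x\in\Lambda_{\le n}$, and $\gr_nV$ for the image of $V_{\le n}$. The \emph{leading coefficient} of $x\neq0$ is $x_{[\deg x]}$. The bracket and the form are compatible with these identifications.

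We need two $k[z]$-modules:
\begin{align*}
\fn&=k[z](z-1)\ii\oplus k[z]\jj\oplus k[z]\ii\jj,\\
\cL&=k[z]\frac{\ii}{g(z-1)}\oplus k[z]\frac{\jj}{g(z^2-1)}\oplus k[z]\frac{\ii\jj}{g(z^2-1)}.
\end{align*}
The generators of $\fn$ have degree $1$ and those of $\cL$ have degree $-m-1$. In both cases their leading coefficients form a basis of $\fsl_2(k)$. Since $[\jj,\ii\jj]=2(z^2-1)\ii$, the module $\fn$ is a Lie algebra. It is generated over $k$ by $\fn_{\le1}$, because $\fsl_2(k)$ is perfect. As $g(1)\ne0$, the quotient $\fn/g\fn$ is the pure part of $A_R$. The module $\cL$ consists of those $\varphi$ with $(g\fn,\varphi)\subset k[z]$, so $[\fn,\cL]\subset\cL$. Also
\begin{equation}\label{eq:denominator}
g^2(z-1)^2(z+1)\,(\cL,\cL)\subset k[z].
\end{equation}

Let $\langle\xi,\varphi\rangle$ be the coefficient of $z^{-1}$ in $(\xi,\varphi)$, and put $H=\cL_{\le-2}$. Then $\dim H=3m$, and an element of $H$ of degree $-n-1$ annihilates $\fn_{\le n-1}$ but not $\fn_{\le n}$. Hence the pairing identifies $H$ with the dual of $\fn/g\fn$.

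Let $\cP$ be the ring of polynomials over $k$ on the $4m$-dimensional $k$-space $A_R$. Each $\xi\in\fn$ acts on $\cP$ by the derivation
\[
(\xi P)(y)=\tfrac{\partial}{\partial\tau}P(y+\tau y\xi)\big|_{\tau=0}.
\]
This is a Lie algebra action which commutes with left translations and does not raise degrees. Define $dP(y)\in H$ by $\langle\xi,dP(y)\rangle=(\xi P)(y)$.

\subsection{Doubly Ruled Sets}

Let $A_R^1$ be the group of elements of norm one. For $y\in A_R^1$ and $a\in\cC$, the map $b\mapsto y\gamma_a^{-1}\gamma_b$ is affine linear and sends $\cC$ to a conic in $A_R^1$ through $y$. The vector $\ii a$ is tangent to $\cC$ at $a$, and
\begin{equation}\label{eq:tangent}
\gamma_a^{-1}\,\ii a\jj=\tfrac12\,n(a),\qquad\text{where}\quad n(a)=(z-1)\ii+\ii a\jj\in\fn_{\le1}.
\end{equation}
The leading coefficient of $n(a)$ has square $\alpha+\alpha a\bar a=0$, so it is nilpotent. Different points $a$ give non-proportional nilpotents.

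\begin{defn}
A non-empty set $T\subset A_R^1$ is \emph{doubly ruled in degree $n$} if for each $y\in T$ there are $a_y\ne a'_y$ in $\cC$ such that every $P\in\cP$ of degree at most $n$ that vanishes on $T$ satisfies
\[
(n(a_y)P)(y)=(n(a_y')P)(y)=0\qquad\text{for all }y\in T.
\]
\end{defn}

\begin{lem}\label{lem:reduction}
Let $Y\subset X_g$ be non-empty and $K\ge2$. Suppose that every vertex of $Y$ has at least $K$ neighbors that are not unique neighbors of $Y$. Then there is a set $T$ which is doubly ruled in degree $K/4$ and has $|T|\le2^mK|Y|$.
\end{lem}

\begin{proof}
Choose $K$ such neighbors for each vertex of $Y$, and let $T_0$ be the set of chosen vertices. After a left translation, $1\in T_0$. Let $T$ be the set of elements of $A_R^1$ whose class lies in $T_0$. The ring $R$ has at most $2^m$ square roots of $1$, so $|T|\le2^mK|Y|$.

For $y\in T$ there are two points $a\in\cC$ for which the class of $y\gamma_a^{-1}$ lies in $Y$. For each of them, $y\gamma_a^{-1}\gamma_b\in T$ for at least $K$ points $b\in\cC$. If $P$ vanishes on $T$ and $2\deg P<K$, then by B\'ezout's theorem $P(y\gamma_a^{-1}\gamma_b)$ vanishes identically on the conic $b\bar b=-1$. Differentiate at $b=a$ and use \eqref{eq:tangent}.
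\end{proof}

\begin{thm}[Doubly ruled sets are large]\label{thm:ruled}
There is an absolute constant $C_0\geq1$ such that, for every integer $D\ge1$, a set $T$ which is doubly ruled in degree $C_0m^4D$ satisfies $|T|\ge\binom{D+d+1}{d+1}$.
\end{thm}

\subsection{Vertex Expansion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Y$ and $K$ be as in Lemma~\ref{lem:reduction}, and put $D=\lfloor K/(4C_0m^4)\rfloor$. If $D\ge1$, Theorem~\ref{thm:ruled} gives
\[
2^mK|Y|\ge\Bigl(\frac{D+1}{d+1}\Bigr)^{d+1}\ge\Bigl(\frac K{12C_0m^5}\Bigr)^{d+1}.
\]
Since $d\ge m$, it follows that $K\le Cm^5|Y|^{1/d}$ for an absolute constant $C$. This also holds if $D=0$. So every non-empty set $Y$ has a vertex which shares at most $Cm^5|Y|^{1/d}$ of its neighbors with the rest of $Y$. Remove that vertex and use induction on $|Y|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:examples}]
For the first part we follow \cite{KK}. Let $Y$ be the subgroup generated by the $\gamma_a^2=2(1+z)(z+a\jj)$. A neighbor $y\gamma_a$ of $y\in Y$ is also adjacent to $y\gamma_a^2\ne y$, so $Y$ has no unique neighbors. The elements $z+a\jj$ have norm one, and the automorphism $(z,\ii,\jj)\mapsto(-z,\ii,-\jj)$ changes their sign. So products of an even number of them lie in the $k[z^2]$-span of $1,\ii,z\jj,z\ii\jj$. Modulo $g_0$, this span is a matrix algebra over a ring with $q^{s/2}$ elements, and it has at most $q^{3s/2}$ elements of norm one. Reduction modulo $g_0$ on $A_R^1$ has a kernel of size at most $q^{3(m-s)}$. Hence $|Y|\le2q^{3m-3s/2}$.

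For the second part, let $Y$ be the Morgenstern graph of level $g$ over $\F_{q_0}$. It is a $(q_0+1)$-regular subgraph of $X_g$ with at most $q_0^{3m}$ vertices, so $|N(Y)|\le|Y|+(q-q_0)|Y|$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:dichotomy} and~\ref{thm:family}]
For $g$ irreducible of even degree, $s=m$ if $g$ is even and $s=0$ otherwise. So Theorem~\ref{thm:dichotomy} follows from Proposition~\ref{prop:examples} and Theorem~\ref{thm:main}.

For Theorem~\ref{thm:family}, assume $C\ge1$, let $m\ge3/\epsilon$ be even, and take a prime $q$ between $(Cm^5)^{4/\epsilon}$ and twice this number. An irreducible $g$ of degree $m$ can be found deterministically in time polynomial in $q$ and $m$ \cite{Sho}. If it is even, replace it by $g(z+1)$, whose coefficient of $z^{m-1}$ is $m\ne0$. For $|Y|\le|X_g|^{1-\epsilon}$ we have $|Y|^{1/(3m-4)}\le q^{1-\epsilon/2}$, while $Cm^5\le q^{\epsilon/4}$. Finally $m=O(\log|X_g|)$.
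\end{proof}

\section{The Conormal Space}\label{sec:conormal}

We now begin the proof of Theorem~\ref{thm:ruled}. Assume that $T$ is doubly ruled in degree $C_0m^4D$ and that $|T|<\binom{D+d+1}{d+1}$. Put
\[
\nu_0=3m-d=\max(3,\tfrac32s)+1,\qquad r=100m+1,\qquad L=30r^2 .
\]

If $u\in\cP$ does not vanish identically on $T$, we may \emph{shrink} $T$ to $T_u=\{y\in T:u(y)\ne0\}$. If $P$ vanishes on $T_u$ then $uP$ vanishes on $T$, so $T_u$ is still doubly ruled, in a degree smaller by $\deg u$. We will shrink by functions of total degree $O(m^4D)$, and will use the ruling only in degree $O(m^4D)$. All implied constants are absolute and independent of $C_0$, so this is legitimate for $C_0$ large.

\subsection{Many Equations}

\begin{lem}\label{lem:equations}
After translating and shrinking $T$, there are polynomials $Q_1,\dots,Q_{\nu_0}$ of degree at most $D$ which vanish on $T$ and whose differentials are independent at every point of $T$.
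\end{lem}

\begin{proof}
Translate so that $1\in T$. Let $y_0\in R$ be the scalar part of $y$, and shrink by its norm to $k$, a polynomial of degree $m$. Now $y_0$ is a unit for all $y\in T$. Let $x_1,\dots,x_{3m}$ be linear coordinates of the pure part of $y$. Their differentials form a basis of $H$ at each $y\in T$. Indeed, if $\xi\in A_R$ is pure and $y\xi=c\in R$, then $\xi=c\bar y$ has scalar part $cy_0=0$, so $\xi=0$.

In any $d+1$ or more of the variables $x_i$ there is a non-zero polynomial of degree at most $D$ that vanishes on $T$. Let $Q_1$ be such a polynomial in all the $x_i$, of least degree. It is not constant, and it is not a $p$-th power, where $p$ is the characteristic. So some $\partial Q_1/\partial x_i$ is non-zero, and by minimality it does not vanish on all of $T$. Shrink by it, discard the variable $x_i$, and repeat. This can be done $3m-d=\nu_0$ times. In the discarded variables, the Jacobian matrix is triangular with non-zero diagonal.
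\end{proof}

\subsection{The Two Directions as Vector Fields}

There is a polynomial $Q$ of degree at most $D$ vanishing on $T$, and a $\xi\in\fn_{\le1}$, such that $\xi Q$ does not vanish on all of $T$. Otherwise the space of all such $Q$ would be stable under $\fn_{\le1}$, hence under $\fn$, and $dQ_1$ would vanish on $T$.

Let $\xi(x,x')\in\fn_{\le1}$ be the element with $\xi(x,x')_{[1]}=\left(\begin{smallmatrix}-xx'&x^2\\-x'^2&xx'\end{smallmatrix}\right)$. Up to scalars these matrices are all the nilpotents. Write
\[
\xi(x,x')Q=P_0x^2+2P_1xx'+P_2x'^2,\qquad\Delta=P_1^2-P_0P_2 .
\]
Nilpotents span $\fsl_2(k)$. So after conjugating the identification with $\fsl_2(k)$, we may assume that $P_0$ does not vanish on all of $T$, and we shrink by $P_0$. At each $y\in T$ the quadratic form is now non-zero, and it vanishes in the two directions $n(a_y)$ and $n(a'_y)$. Hence $\Delta(y)$ is a non-zero square. Put
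\[
\cO=\cP[\rho]/(\rho^2-\Delta),\qquad\Omega=\{(y,\rho):y\in T,\ \rho\in k,\ \rho^2=\Delta(y)\}.
\]
The \emph{height} of $G_0+G_1\rho\in\cO$ is $\max(\deg G_0,D+\deg G_1)$. It is subadditive under products. A \emph{section} of $\fn$ or $\cL$ is an element of $\cO\otimes_k\fn$ or $\cO\otimes_k\cL$, and its height is the largest height of its coordinates. Define
\[
E=\Delta\,\xi(-P_1+\rho,P_0),\qquad F=\Delta\,\xi(-P_1-\rho,P_0).
\]
These are sections of $\fn_{\le1}$ of height at most $4D$. At each point of $\Omega$ they are non-zero multiples of $n(a_y)$ and $n(a'_y)$, in some order.

The action of $\fn$ extends to $\cO[1/\Delta]$ by $\xi\rho=\rho\,\xi(\Delta)/2\Delta$, so every section of $\fn$ acts there as a derivation. Because of the factor $\Delta$, the derivations $E$ and $F$ preserve $\cO$, and they raise heights by at most $4D$. If $G_0+G_1\rho$ vanishes on $\Omega$, then $G_0$ and $G_1$ vanish on $T$. Therefore:
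\begin{equation}\label{eq:tangency}
\text{if $G\in\cO$ has height $O(m^4D)$ and vanishes on $\Omega$, then so do $EG$ and $FG$.}
\end{equation}
From now on we use only \eqref{eq:tangency}. As before, it persists if we shrink $\Omega$ by an element of $\cO$ of height $O(m^4D)$.

For sections $Z,W$ of $\fn$ and $\psi$ of $\cL$, put
\[
\lb Z,W\rb=Z(W)-W(Z)+[Z,W],\qquad\nabla_Z\psi=Z(\psi)+[Z,\psi],
\]
where $Z(\cdot)$ differentiates the coordinates. Then $\lb Z,W\rb$ acts as the commutator of the derivations $Z$ and $W$, and $[\nabla_Z,\nabla_W]=\nabla_{\lb Z,W\rb}$. The value of $\nabla_Z\psi$ at a point $\omega$ depends on $Z$ only through $Z(\omega)$. We abbreviate $\sE=\nabla_E$ and $\sF=\nabla_F$.

A section \emph{lies in} a family of subspaces $V(\omega)$ if its value at every $\omega\in\Omega$ is in $V(\omega)$. It has \emph{degree at most $n$} if it lies in $\Lambda_{\le n}$. At a point $\omega$ we write $e=E(\omega)_{[1]}$, $f=F(\omega)_{[1]}$ and $h=[e,f]$. Up to non-zero scalars, these form a standard basis of $\fsl_2(k)$.

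\begin{lem}\label{lem:calculus}
The following hold for $\sE$, and likewise for $\sF$.
\begin{enumerate}
\item If $\psi$ has height $O(m^4D)$ and degree at most $n$, then $\sE\psi$ has degree at most $n+1$, and $(\sE\psi)_{[n+1]}=[e,\psi_{[n]}]$ at every point.
\item Let $\psi,b_1,\dots,b_l$ have height $O(m^2D)$, where $l=O(m^2)$. Suppose that the $b_i$ are independent at every point and that $\psi$ lies in their span. If $\psi(\omega)=\sum c_ib_i(\omega)$, then
$\sE\psi(\omega)-\sum c_i\,\sE b_i(\omega)\in\spn\{b_i(\omega)\}$.
\end{enumerate}
\end{lem}

\begin{proof}
For the first part, apply \eqref{eq:tangency} to the coordinates of $\psi$ of degree greater than $n$. For the second, apply it to the coordinates of $b_1\wedge\dots\wedge b_l\wedge\psi$. This gives the claim for the derivation $E$ in place of $\sE$, and the bracket terms cancel at $\omega$.
\end{proof}

At each point, define
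\[
\ft_n=kh\quad(n\text{ even}),\qquad\ft_n=ke+kf\quad(n\text{ odd}).
\]
These are the leading coefficients that occur on a closed orbit. The spaces $\ft_0$ and $\ft_1$ are orthogonal, and the form is non-degenerate on each. The following facts are immediate from the multiplication table of $\fsl_2$.
\begin{enumerate}[label=(T\arabic*)]
\item If $[e,v],[f,v]\in\ft_{n+1}$, then $v\in\ft_n$.
\item If $0\ne v\in\ft_n$, then $[e,v]$ and $[f,v]$ span $\ft_{n+1}$.
\item If $0\ne v\in\ft_n$, then $[\ft_\ell,v]=\ft_{n+\ell}\cap v^\perp$ for every $\ell$.
\end{enumerate}

\subsection{The Annihilator of the Brackets}

Let $\cB_\ell$ be the set of brackets $\lb Z_1,\lb Z_2,\dots,Z_l\rb\dots\rb$ with $1\le l\le\ell$ and $Z_i\in\{E,F\}$. They are sections of $\fn_{\le\ell}$ of height at most $4\ell D$. Let $\cD_\ell(\omega)$ be the span of their values. The degree $l$ coefficient of a bracket of length $l$ is the same bracket of $e$ and $f$. So (T2) gives
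\begin{equation}\label{eq:brackets}
\gr_\ell\cD_\ell(\omega)\supset\ft_\ell\qquad(\ell\ge1).
\end{equation}
Let $\cN_\ell(\omega)\subset H$ be the annihilator of $\cD_\ell(\omega)$. For $\ell=O(m)$ it contains $dQ_1(y),\dots,dQ_{\nu_0}(y)$, by repeated use of \eqref{eq:tangency}.

\begin{lem}\label{lem:basis}
After shrinking $\Omega$, there is an $\ell_0\in[r,r+3m]$ such that $\cN:=\cN_{\ell_0}=\cN_{\ell_0+1}$ has constant dimension $\nu\ge\nu_0$. There are integers $d_1,\dots,d_\nu\le-2$ and sections $\beta_i\in\cO\otimes\cL_{\le d_i}$ of height $O(m^2D)$ which lie in $\cN$. For every $n$ and $\omega$, the coefficients $\beta_i(\omega)_{[n]}$ with $d_i=n$ form a basis of $\gr_n\cN(\omega)$.
\end{lem}

\begin{proof}
The number $\min_\omega\dim\cN_\ell(\omega)$ is non-increasing in $\ell$ and is at most $3m$. Choose $\ell_0$ so that it has the same value $\nu$ at $\ell_0$ and $\ell_0+1$.

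Multiply the generators of $\cL$ by powers of $z$ to get a basis of $H$, and number it by increasing degree. Consider the matrix of pairings, with rows indexed by $\cB_{\ell_0}$ and columns by this basis. Among its minors of size $3m-\nu$ that do not vanish on all of $\Omega$, choose a minor $u$ for which the set $I$ of omitted columns has the largest sum. Shrink by $u$, which has height $O(m^2D)$. Now $\cN_{\ell_0}$ has dimension $\nu$ everywhere, so it equals $\cN_{\ell_0+1}$.

Cramer's rule gives a basis $\beta_i$, $i\in I$, where $\beta_i$ has coordinate $u$ at $i$ and $0$ elsewhere in $I$. Its coordinate at $i'\notin I$ is, up to sign, the minor in the same rows that omits $(I\setminus\{i\})\cup\{i'\}$. For $i'>i$ this vanishes on $\Omega$ by the choice of $I$, and we replace it by $0$. Let $d_i$ be the degree of the $i$-th basis vector.
\end{proof}

If $\psi$ has degree at most $-3$, it annihilates $\fn_{\le1}$, and in particular $Z(E)$ for every $Z$. By the invariance of the form, we then have on $\Omega$
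\begin{equation}\label{eq:leibniz}
E\langle Z,\psi\rangle=\langle\lb E,Z\rb,\psi\rangle+\langle Z,\sE\psi\rangle,
\end{equation}
and similarly for $F$.

\begin{lem}\label{lem:shape}
If $\psi$ has height $O(m^2D)$ and lies in $\cN_{\le-3}$, then $\sE\psi$ and $\sF\psi$ lie in $\cN$. Moreover, there is an even $\kappa$ with $4\le\kappa\le m+1$ and $\nu\le3\kappa/2$ such that, at every point, $\gr_n\cN\subset\ft_n$ for all $n$, with equality for $-\kappa\le n\le-2$.
\end{lem}

Here $\cN_{\le n}$ denotes, as usual, the elements of $\cN$ of degree at most $n$.

\begin{proof}
The section $\sE\psi$ lies in $H$. For $Z\in\cB_{\ell_0}$, the left side of \eqref{eq:leibniz} vanishes by \eqref{eq:tangency}, and the middle term vanishes because $\cN=\cN_{\ell_0+1}$. So $\sE\psi$ lies in $\cN$, and so does $\sF\psi$.

Applying this to the $\beta_i$, we see that bracketing with $e$ or $f$ maps $\gr_n\cN$ into $\gr_{n+1}\cN$ for $n\le-3$. Since $\cN$ annihilates $E$ and $F$, we have $\gr_{-2}\cN\subset\{e,f\}^\perp=\ft_{-2}$. By (T1), $\gr_n\cN\subset\ft_n$ for all $n$. By (T2), equality holds for $\min d_i<n\le-2$, and also for $n=\min d_i$ if this is even. Let $-\kappa$ be the least even $d_i$. Then $\nu\le3\kappa/2$, and $\kappa\ge4$ because $\nu\ge4$.
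\end{proof}

Since $\nu>3s/2$, we have $\kappa>s$. The next two sections show that $\kappa\le s$.

\section{The Serre Relations}\label{sec:serre}

Consider the operators
\[
S_E=\sE^3\sF-3\sE^2\sF\sE+3\sE\sF\sE^2-\sF\sE^3,\qquad
S_F=\sF^3\sE-3\sF^2\sE\sF+3\sF\sE\sF^2-\sE\sF^3 .
\]
The relations $S_E=S_F=0$ are the Serre relations of affine $\fsl_2$. In our setting they hold up to shorter products.

\begin{lem}\label{lem:serre}
For every section $\psi$ and every $\omega\in\Omega$, the vectors $S_E\psi(\omega)$ and $S_F\psi(\omega)$ are linear combinations of the values at $\omega$ of products of at most three operators $\sE,\sF$ applied to $\psi$.
\end{lem}

\begin{proof}
We have $S_E=\nabla_W$, where $W=\lb E,\lb E,\lb E,F\rb\rb\rb$. Since $[e,[e,[e,f]]]=0$, the vector $W(\omega)$ is in $\fn_{\le3}$, and it annihilates $\cN(\omega)$. By Lemma~\ref{lem:shape}, $\cN/\cN_{\le-5}$ has dimension $4$, so the annihilator of $\cN(\omega)$ in $\fn_{\le3}$ has dimension $9-4=5$. It contains $\cD_3(\omega)$, which has dimension at least $5$ by \eqref{eq:brackets}. Hence $W(\omega)\in\cD_3(\omega)$, and the claim for $S_E$ follows. The case of $S_F$ is symmetric.
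\end{proof}

A \emph{word of degree $n$} is a section obtained by applying $n-d_i$ operators $\sE,\sF$ to some $\beta_i$. It belongs to $\cO\otimes\cL_{\le n}$, and for $n\le L$ its height is $O(m^2D)$. Let $h_{-4}$ be the $\beta_i$ with $d_i=-4$, and for even $n\ge-4$ put
\[
e_{n+1}=\sE h_n,\qquad f_{n+1}=\sF h_n,\qquad h_{n+2}=\sE\sF h_n .
\]
At every point, $h_n,e_n,f_n$ have degree $n$, and their leading coefficients are non-zero multiples of $h,e,f$. We call these words \emph{basic}, together with the $\beta_i$ for which $d_i\le-5$. Let $M_n(\omega)$ be the span of the values of the basic words of degree at most $n$. These values have independent leading terms. Hence $M_n\cap\Lambda_{\le l}=M_l$ for $l\le n$, and
\begin{equation}\label{eq:grM}
\gr_lM_n\subset\ft_l\ \text{ for all }l,\qquad\gr_lM_n=\ft_l\ \text{ for }-\kappa\le l\le n .
\end{equation}
By Lemma~\ref{lem:shape}, $M_n=\cN_{\le n}$ for $n\le-2$.

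\begin{prop}[The derivatives span only half of $\cL$]\label{prop:growth}
For $n\le L$, every word of degree $n$ lies in $M_n$.
\end{prop}

\begin{proof}
For $n\le-2$ this follows from Lemma~\ref{lem:shape}. Assume that it holds for all degrees up to $n$, where $-2\le n<L$. Let $M'(\omega)$ be the span of $M_n(\omega)$ and the values of $\sE b$ and $\sF b$, for $b$ basic of degree $n$. Lemma~\ref{lem:calculus} gives the following rule for sections of height $O(m^2D)$:
\begin{equation}\label{eq:rule}
\text{$\sE$ and $\sF$ carry sections lying in $M_l$ into $M_{l+1}$ if $l<n$, and into $M'$ if $l=n$.}
\end{equation}
In particular, all words of degree $n+1$ lie in $M'$, and it suffices to show that $M'=M_{n+1}$. If $n$ is even, this holds by definition. So let $n\ge-1$ be odd. Since $\sE f_n=h_{n+1}$, we have to treat $\sE e_n$, $\sF f_n$ and
\[
\theta=(\sE\sF-\sF\sE)h_{n-1}=h_{n+1}-\sF e_n .
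\]
We show that all three lie in $M_n$.

\emph{Step 1: $\sE e_n$ and $\sF f_n$.} By Lemma~\ref{lem:serre}, $S_Eh_{n-3}$ lies in $M_n$. Write it as $\sE\psi_1-\sF\psi_2$, where
\[
\psi_1=(\sE^2\sF-3\sE\sF\sE+3\sF\sE^2)h_{n-3},\qquad\psi_2=\sE^3h_{n-3}.
\]
Both lie in $M_n$, and we compute their coefficients of degree $n$ by Lemma~\ref{lem:calculus}. For $\psi_2$ we get $0$, so $\psi_2$ lies in $M_{n-1}$ and $\sF\psi_2$ lies in $M_n$. For $\psi_1$ we get a non-zero multiple of $e$: in a standard basis, the three terms applied to $h$ give $-4e+12e+0=8e$. By the second part of Lemma~\ref{lem:calculus}, $\sE e_n$ lies in $M_n$. The same argument with $S_F$ handles $\sF f_n$. Therefore $M'=M_{n+1}+k\theta$ at every point.

\emph{Step 2: $\sE\theta$ and $\sF\theta$ lie in $M'$.} By Lemma~\ref{lem:serre}, $M'$ contains the values of
\[
S_Ef_{n-2}=\sE^3(\sF f_{n-2})-3\sE\theta-\sF(\sE e_n).
\]
The word $\sF f_{n-2}$ has zero coefficient in degree $n-1$, so it lies in $M_{n-2}$. By \eqref{eq:rule} and Step 1, the first and last terms lie in $M'$. As $3\ne0$ in $k$, so does $\sE\theta$.

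Similarly, put $h'=\sF e_{n-2}$. The difference $h'-h_{n-1}$ has coefficient zero in degree $n-1$, because $[f,[e,h]]=[e,[f,h]]$. So it lies in $M_{n-2}$, and so does $\sE e_{n-2}$. By \eqref{eq:rule},
\[
S_Fe_{n-2}=\sF^3(\sE e_{n-2})+3\sF(\sE\sF-\sF\sE)h'-\sE\sF^2h'
\equiv3\sF\theta-\sE(\sF f_n)\pmod{M'} .
\]
Hence $\sF\theta$ lies in $M'$.

\emph{Step 3: $\theta$ lies in $M_n$.} The coefficient of $\theta$ in degree $n+1$ is a multiple of $[h,h]=0$, so $\theta$ has degree at most $n$. Suppose that $\theta(\omega_0)\notin M_n(\omega_0)$. The generators of $\cL$ give three coordinates in each degree. In each degree $l\le n$, choose a subset of them onto which $\gr_lM_n(\omega_0)$ projects isomorphically. Let $u$ be the determinant of the basic words $b$ of degree at most $n$ in the chosen coordinates. It is block triangular and $u(\omega_0)\ne0$. For the rest of this step only, shrink $\Omega$ by $u$.

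Cramer's rule gives a section $\theta'=u\theta-\sum c_bb$, with $c_b\in\cO$, whose chosen coordinates are all zero. It has height $O(m^4D)$, and $\theta'(\omega_0)\notin M_n(\omega_0)$. Wherever $\theta'$ is non-zero, its leading coefficient is not in the corresponding space $\gr_lM_n$. By Step 2 and the Leibniz rule,
\begin{equation}\label{eq:theta}
\sE\theta'\text{ and }\sF\theta'\text{ lie in }M_{n+1}+k\theta'.
\end{equation}

Let $l\le n$ be the largest degree of a value of $\theta'$, and let $v$ be the leading coefficient at a point where it is attained. By Lemma~\ref{lem:calculus} and \eqref{eq:theta}, both $[e,v]$ and $[f,v]$ are in $\gr_{l+1}M_{n+1}\subset\ft_{l+1}$. So $v\in\ft_l$ by (T1). Since $v\notin\gr_lM_n$, it follows from \eqref{eq:grM} that $l<-\kappa\le-4$.

Thus $\theta'$, $\sE\theta'$ and $\sF\theta'$ have degree at most $-4$, and \eqref{eq:theta} says that the last two lie in $\cN+k\theta'$. Now $\theta'$ annihilates $\cB_1$. If it annihilates $Z\in\cB_\ell$ on $\Omega$, with $\ell<\ell_0$, then by \eqref{eq:tangency} and \eqref{eq:leibniz} it annihilates $\lb E,Z\rb$ and $\lb F,Z\rb$. By induction $\theta'$ lies in $\cN\subset M_n$, which is a contradiction.
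\end{proof}

Fix a point $\omega\in\Omega$, and write $M=M_L(\omega)$ and $\cD_\ell=\cD_\ell(\omega)$. If $Z\in\cB_\ell$ and $b$ is basic of degree $n$, then $\nabla_Zb=[Z,b]+Z(b)$ is a combination of words of degree at most $n+\ell$, and $Z(b)$ has degree at most $n$. So Proposition~\ref{prop:growth} gives
\begin{equation}\label{eq:module}
[\cD_\ell,\psi]\subset M+\Lambda_{\le\deg\psi}\qquad\text{for }0\ne\psi\in M\text{ with }\ell+\deg\psi\le L .
\end{equation}

\section{Recovering the Subfield}\label{sec:subfield}

What remains is linear algebra over $k(z)$. We have $k$-spaces $\cD_\ell\subset\fn_{\le\ell}$ and $M\subset\cL_{\le L}$ satisfying \eqref{eq:brackets}, \eqref{eq:grM} and \eqref{eq:module}, and an even number $\kappa$ with $4\le\kappa\le m+1$. Choose $\varphi_1\in\cN(\omega)$ of degree $-\kappa$. Since $\ell_0\ge r$,
\begin{equation}\label{eq:orthogonal}
\langle\cD_r,\varphi_1\rangle=0 .
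\end{equation}
Choose $\varphi_2,\varphi_3\in M$ of degree $1-\kappa$ with leading coefficients $e,f$. Then $\varphi_1,\varphi_2,\varphi_3$ is a basis of the pure quaternions over $k(z)$. The dual basis $\varphi_1^*,\varphi_2^*,\varphi_3^*$ has degrees $\kappa,\kappa-1,\kappa-1$. Put
\[
U=(M,\varphi_1)\subset k(z).
\]
By \eqref{eq:grM}, $U$ has elements of every even degree from $-2\kappa$ to $L-\kappa$.

\subsection{Parity of Degrees}

\begin{lem}\label{lem:parity}
Let $0\ne\psi\in M$.
\begin{enumerate}
\item Every element of $(M,\psi)$ of degree greater than $2\deg\psi$ has even degree.
\item If $\deg\psi>-\kappa$ is odd, then $(M,\psi)_{\le L-\kappa}\subset U+\KK_{\le2\deg\psi}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\chi\in M$ with $\deg\chi>\deg\psi$. If the leading coefficients of $\chi$ and $\psi$ are not orthogonal, then their degrees have the same parity, and $(\chi,\psi)$ has the even degree $\deg\chi+\deg\psi$. If they are orthogonal, then by (T3) and \eqref{eq:brackets} there is $\xi\in\cD_{\deg\chi-\deg\psi}$ such that $[\xi,\psi]$ has the same leading term as $\chi$. By \eqref{eq:module} there is $\chi'\in M$ congruent to $[\xi,\psi]$ modulo $\Lambda_{\le\deg\psi}$. Since $([\xi,\psi],\psi)=0$, replacing $\chi$ by $\chi-\chi'$ lowers its degree and changes $(\chi,\psi)$ only by an element of $\KK_{\le2\deg\psi}$. The first part follows by induction.

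For the second part, let $n$ be even with $2\deg\psi<n\le L-\kappa$. Then $\ell=n+\kappa-\deg\psi$ is odd and positive. The leading coefficient of $[\varphi_1,\psi]$ is a non-zero element of $\ft_1$, so there is $\xi\in\cD_\ell$ for which
\[
(\xi,[\varphi_1,\psi])=([\xi,\varphi_1],\psi)=-([\xi,\psi],\varphi_1)
\]
has degree $n$. By \eqref{eq:module}, this element is congruent modulo $\KK_{\le2\deg\psi}$ both to an element of $(M,\psi)$ and to an element of $U$. By the first part, we can use such elements to lower the degree of any element of $(M,\psi)_{\le L-\kappa}$ until it is at most $2\deg\psi$.
\end{proof}

Let $S\subset k(z)$ be the $k$-span of the coordinates $(\varphi_j^*,\psi)$ of all $\psi\in M_{\le r}$, and let $S^b$ be the span of products of $b$ elements of $S$. Let $B\in k[z]$ be the determinant of $\varphi_1,\varphi_2,\varphi_3$ with respect to the generators of $\cL$. By Cramer's rule,
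\begin{equation}\label{eq:S}
BS\subset k[z],\qquad\deg B\le3m,\qquad S\subset\KK_{\le r+\kappa}\subset\KK_{\le2r}.
\end{equation}
The space $S$ contains $1$. Taking $j=1$ and $\psi$ of degree $2-\kappa$ or $r-1$, we see that it also contains an element $x_1$ of degree $2$ and an element $x_2$ of degree at least $r$.

\begin{lem}\label{lem:multipliers}
Every non-zero element of $S^{5r}$ has even degree.
\end{lem}

\begin{proof}
Put $U'=U+\KK_{\le2-2\kappa}$. By Lemma~\ref{lem:parity}, its elements of degree greater than $2-2\kappa$ have even degree, and $(\chi,\varphi_j)\in U'$ for $j=1,2,3$ and all $\chi\in M_{\le L-1}$.

Conversely, suppose that $\chi\in\Lambda_{\le L-1}$ satisfies $(\chi,\varphi_j)\in U'$ for all $j$, and has degree $n>2-\kappa$. If $n$ is odd, parity forces its leading coefficient to be orthogonal to $h$. If $n$ is even, parity forces it to be orthogonal to $e$ and $f$. So it is in $\ft_n$, and we may subtract an element of $M$ and continue. Hence $\chi\in M+\Lambda_{\le2-\kappa}$.

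In particular, $w\varphi_j^*\in M+\Lambda_{\le0}$ for $w\in U_{\le L-3r}$. Since $r$ is odd, $M_{\le r}$ is spanned by elements $\psi$ of degree exactly $r$. Pairing with these and using Lemma~\ref{lem:parity}, we get
\[
S\cdot U_{\le L-3r}\subset U+\KK_{\le2r}.
\]
By induction on $b$ and \eqref{eq:S}, it follows that $wS^b\subset U+\KK_{\le2br}$ whenever $w\in U$ and $0\le\deg w\le L-3r-2br$.

Take $b=5r$, and $w\in U$ of even degree in $(15r^2,15r^2+2]$. A non-zero $x\in S^b$ has degree at least $-3mb\ge-5r^2$. So $wx$ has degree greater than $2br$, and this degree is even by Lemma~\ref{lem:parity}.
\end{proof}

\subsection{The Involution}

\begin{lem}\label{lem:field}
The field $\cF=k(S)$ is the fixed field of an involution $\sigma:z\mapsto a-z$, for some $a\in k$.
\end{lem}

\begin{proof}
The place $\infty$ of $k(z)$ has ramification index $1$ or $2$ over $\cF$, because $\deg x_1=2$. Suppose that it is $1$. Put $n=[\cF:k(x_1)]$, so that $n\le3m+2\le r$ by \eqref{eq:S}. The spaces $k(x_1)S^b$ increase strictly until they reach $\cF$, so $S^n$ contains a basis $y_1,\dots,y_n$ of $\cF$ over $k(x_1)$. The functions $x_1^iy_j$ with $0\le i\le4r$ span a subspace of $S^{5r}$ of dimension $(4r+1)n$.

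By \eqref{eq:S}, the poles of $S$ are bounded by a divisor of $\cF$ of degree at most $3r$. So the poles of our subspace are bounded by a divisor of $\cF$ of degree at most $4rn+3rn$. By Lemma~\ref{lem:multipliers}, all its non-zero elements have even valuation at the rational place below $\infty$. Its dimension is therefore at most $7rn/2+1$, a contradiction.

Hence the index is $2$, and $x_2$ has a pole of order at least $r/2>3m$ at the place of $\cF$ below $\infty$. By \eqref{eq:S}, no finite place of $k(z)$ lies above that place. So $[k(z):\cF]=2$, and the non-trivial automorphism of $k(z)$ over $\cF$ fixes $\infty$.
\end{proof}

Put $\zeta=(z-a/2)^2$, so that $\cF=k(\zeta)$. By the definition of $S$,
\begin{equation}\label{eq:descent}
M_{\le r}\subset\cF\varphi_1+\cF\varphi_2+\cF\varphi_3 .
\end{equation}

\begin{lem}\label{lem:gram}
Let $b=(\varphi_1,\varphi_1)$. Then $(\varphi_i,\varphi_j)\in b\cF$ for all $i,j$, and $\cF=k(z^2)$.
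\end{lem}

\begin{proof}
Let $n=(r+\kappa+6m-1)/2$, and let $V$ be the space of functions $P(\zeta)/(B\,\sigma(B))$ with $P$ a polynomial of degree at most $n$. By \eqref{eq:S} we have $S\subset V$, so $M_{\le r}\subset W=\bigoplus_jV\varphi_j$. Now $\dim W=3(n+1)$ and $\dim M_{\le r}\ge\frac32(r+\kappa+1)$, so the codimension is at most $9m$.

The space $\sum_j(M_{\le r},\varphi_j)$ is contained in $U'$, so the positive degrees that occur in it are even. By \eqref{eq:denominator}, all its degrees are between $-2m-3$ and $r$. Its dimension is thus at most $r/2+2m+4$, and
\[
\dim\sum_j(W,\varphi_j)\le r/2+29m+4<r .
\]
If two of the entries $(\varphi_i,\varphi_j)$ were independent over $\cF$, this dimension would be at least $2(n+1)>r$. This proves the first claim.

So the form on the pure quaternions is a scalar multiple of a form defined over $\cF$. Therefore $\sigma$ permutes the places at which it is anisotropic. The form is $\operatorname{diag}(\alpha,\,1-z^2,\,-\alpha(1-z^2))$, and these places are $z=1$ and $z=-1$. Since $\sigma$ has only one finite fixed point, it exchanges them, and $a=0$.
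\end{proof}

\subsection{The Symmetry of the Level}

\begin{lem}\label{lem:even}
The function $b=(\varphi_1,\varphi_1)$ is even.
\end{lem}

\begin{proof}
Put $\delta=(\varphi_1,[\varphi_2,\varphi_3])$, which has degree $2-3\kappa$, and put $c=b^2/\delta$, which has degree $-\kappa-2$. Evaluating on the basis $\ii,\jj,\ii\jj$ shows that $\delta^2$ is $-4$ times the Gram determinant. So $\delta^2\in b^3\cF$ and $c^2\in b\cF$. It suffices to show that $c$ is even.

Let $\xi\in\cD_r$. By \eqref{eq:module}, \eqref{eq:descent} and Lemma~\ref{lem:gram},
\[
(\xi,[\varphi_i,\varphi_j])=([\xi,\varphi_i],\varphi_j)\in b\cF+\KK_{\le2-2\kappa}.
\]
Dividing by $\delta$ gives the coordinates of $\xi$ in the basis $\varphi_j$, so these lie in $(b/\delta)\cF+\KK_{\le\kappa}$. Pairing with $\varphi_1$, we get
\begin{equation}\label{eq:pairing}
(\xi,\varphi_1)\in c\cF+\KK_{\le1-\kappa}.
\end{equation}

Write $c=c_++c_-$ with $c_+$ even and $c_-$ odd, and suppose that $c_-\ne0$. We have $\delta=2\alpha B/(g^3(z-1)(z^2-1))$. By \eqref{eq:denominator}, the denominator of $c$ has degree at most $7m+6$. Hence $-14m-12\le\deg c_-\le-\kappa-3$, and $\ell=-3-\deg c_-$ is even with $\kappa\le\ell\le r$.

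Take $\xi\in\cD_\ell$ with $\xi_{[\ell]}=h$. Then $(\xi,\varphi_1)$ has degree $\ell-\kappa\ge0$. By \eqref{eq:pairing} it is congruent modulo $\KK_{\le-3}$ to $cx$, where $x\in\cF$ has degree $\ell+2$. The function $c_+x$ is even, and $c_-x$ has degree exactly $-1$. So the coefficient of $z^{-1}$ in $(\xi,\varphi_1)$ is non-zero, which contradicts \eqref{eq:orthogonal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ruled}]
By \eqref{eq:denominator}, the denominator of $b$ divides $g(z)^2(z-1)^2(z+1)$. Since $b$ is even, it also divides $g(-z)^2(z+1)^2(z-1)$. Hence it divides $g_0^2(z^2-1)$. But $b$ has degree $-2\kappa$, so $2\kappa\le2s+2$. Both $\kappa$ and $s$ are even, so $\kappa\le s$. By Lemmas~\ref{lem:basis} and~\ref{lem:shape},
\[
\tfrac32s<\nu_0\le\nu\le\tfrac32\kappa\le\tfrac32s .
\]
This contradiction shows that $|T|\ge\binom{D+d+1}{d+1}$.
\end{proof}

\end{document}
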